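\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Theo}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Hyp}[Prop]{Assumption}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\qp}{\mathbb Q_p}\newcommand{\zp}{\mathbb Z_p}
\newcommand{\Ocal}{\mathcal O}\newcommand{\Tcal}{\mathcal T}\newcommand{\Vcal}{\mathcal V}
\newcommand{\Dcal}{\mathscr D}\newcommand{\Kcal}{\mathscr K}
\newcommand{\z}{\mathbf z}\newcommand{\nb}{\mathbf n}\newcommand{\hb}{\mathbf h}
\newcommand{\eb}{\mathbf e}\newcommand{\db}{\mathbf d}
\newcommand{\rhobar}{\bar\rho}\newcommand{\eps}{\varepsilon}
\newcommand{\mgot}{\mathfrak m}\newcommand{\pid}{\mathfrak p}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\dif}{\mathrm{dif}}
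\newcommand{\an}{\mathrm{an}}\newcommand{\rig}{\mathrm{rig}}\newcommand{\can}{\mathrm{can}}
\newcommand{\RGamma}{\mathrm R\Gamma}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Det}{Det}\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\res}{res}\DeclareMathOperator{\diag}{diag}
\title{The zeta element of the universal adjoint representation\\[4pt]
\large Kato's general conjecture for adjoint motives of modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Let $T$ be the adjoint of the universal deformation of an odd two-dimensional mod $p$ representation of $\mathrm{Gal}(\bar\Q/\Q)$ satisfying mild hypotheses. We prove that the fundamental line of $T$ has a basis whose value at every eigenform $f$ of weight at least two is the motivic zeta element computing $L(\Ad f,1)$, as predicted by the generalized Iwasawa main conjecture of Kato. Nothing is assumed about the weight, level or slope of $f$ at $p$. The basis is a volume form on the deformation space, obtained by comparing Poincar\'e duality on completed cohomology with Colmez's extension $D\boxtimes\mathbf P^1$. We deduce the Equivariant Tamagawa Number Conjecture for adjoint motives with coefficients in Hecke algebras, and congruences between adjoint $L$-values.
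\end{abstract}
\tableofcontents

\section{Introduction}
Throughout, $p\geq5$ is a prime. This manuscript constructs the zeta element of a universal $p$-adic family of Galois representations of rank three and proves that it generates the fundamental line.

\subsection{Fundamental lines of universal families}
Let $\Sigma\ni p$ be a finite set of primes and let $T$ be a representation of $G_{\Q,\Sigma}$ over a complete local noetherian ring $R$. Its fundamental line is the free $R$-module of rank one
\[
\Delta_\Sigma(T)=\Det_R^{-1}\RGamma(\Z[1/\Sigma],T)\otimes_R\Det_R^{-1}T(-1)^+ .
\]
K.~Kato conjectured in \cite[Conjecture 3.2.2]{Kato} that it has a distinguished basis which, at each point of $\Spec R$ coming from a motive $M$, computes the special value of $L_\Sigma(M^*(1),s)$ at $s=0$. This contains the Tamagawa Number Conjecture of \cite{BK} for all the motives of the family. It also says in what sense congruent motives have congruent special values.

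In \cite{Fou}, O.~Fouquet studied how these lines specialize in automorphic families, with no condition at $p$. He showed that a basis for the family yields a basis at motivic points, and he proposed that completed cohomology should play the role of Betti cohomology over a Hecke algebra. The existence of the basis is a different and harder problem. For the rank two universal deformation of a modular representation, K.~Nakamura \cite{Nak} and P.~Colmez and S.~Wang \cite{CW} interpolated the Beilinson--Kato classes. That the result is a basis is known in many cases \cite{FW,Fou2}, in particular through the main conjecture for individual forms (see \cite{CLW} for the non-ordinary case). We know of no construction in rank greater than two over a universal deformation space whose regular motivic points are dense.

\subsection{Statement of results}
\subsubsection{The zeta element}
Let $\Ocal$ be the ring of integers of a finite extension $E$ of $\qp$, with uniformizer $\varpi$ and residue field $\mathbb F$. Let $\rhobar:G_{\Q,\Sigma}\to\GL_2(\mathbb F)$ be odd, hence modular by \cite{KW}.

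\begin{Hyp}\label{Hyp}
\begin{enumerate}
\item The restriction of $\rhobar$ to $G_{\Q(\zeta_p)}$ is absolutely irreducible.
\item The semisimplification of $\rhobar|G_{\qp}$ is not a twist of $1\oplus1$ or of $1\oplus\bar\chi$, where $\chi$ is the cyclotomic character.
\end{enumerate}
\end{Hyp}

Let $V$ be the universal deformation of $\rhobar$, with no condition at the primes of $\Sigma$, let $R$ be its ring of coefficients and put $T=\ad^0V$. A characteristic zero point $x$ of $\Spec R$ is \emph{classical} if $V_x^*\simeq V_f(-j)$, where $j\in\Z$ and $V_f$ is the cohomological representation of a newform $f$ of weight $k\geq2$. Then $T_x$ is the \'etale realization of the adjoint motive $M_x$ of $f$. This motive is strictly critical in the sense of \cite{Fou}. Its motivic fundamental line
\[
\Delta(M_x)=\Det\Fil^0M_{x,\dR}\otimes\Det^{-1}M_{x,B}(-1)^+
\]
has a complex period map $\per_\C$ to $\C$, and a $p$-adic period map $\per_p$ to $\Delta_\Sigma(T_x)$ given by the inverse of the dual exponential. There is a unique $\z_\Sigma(M_x)\in\Delta(M_x)$ such that
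\[
\per_\C\z_\Sigma(M_x)=L_\Sigma(M_x^*(1),0)=L_\Sigma(\Ad f,1).
\]
These facts are checked in section \ref{SubMotivic}.

\begin{Theo}\label{Main}
Under assumption \ref{Hyp}, there is a unique basis $\z_\Sigma(T)$ of $\Delta_\Sigma(T)$ whose specialization at every classical point $x$ is $\per_p\z_\Sigma(M_x)$.
\end{Theo}

The interpolation is an equality, not an equality up to a unit. The form $f$ may have any weight $k\geq2$ and any character, and it may be supercuspidal at $p$. Two things are not treated. We say nothing about the points of weight one, where $M_x$ is not critical, and we do not twist $T$ by characters.

\subsubsection{Hecke algebras and congruences}
\begin{Cor}\label{CorETNC}
Let $S$ be a finite set of classical points and let $A$ be the image of $R$ in the product of their residue fields. Then $(\per_p\z_\Sigma(M_x))_{x\in S}$ is a basis of the $A$-module $\Delta_\Sigma(T\otimes_RA)$.
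\end{Cor}

The reduced Hecke algebras of classical cusp forms, localized at $\rhobar$, are of this form. So this is the Equivariant Tamagawa Number Conjecture for the adjoint motive with coefficients in the Hecke algebra. When $S$ is a single point, it is the $p$-part of the Bloch--Kato formula for $L(\Ad f,1)$.

The theorem also has a formulation without determinants. A class in $H^1(\Z[1/\Sigma],T_x)$ is a tangent vector at $x$, hence a derivation of $R$. The line $\Det M_{x,B}(-1)^+$ has a canonical basis $\eb$, defined in section \ref{SubMotivic}.

\begin{Cor}\label{CorBracket}
There is a unique continuous alternating $\Ocal$-linear biderivation $\{\ ,\ \}:R\times R\to R$ with the following property. If $x$ is classical, and if $\partial_1,\partial_2\in H^1(\Z[1/\Sigma],T_x)$ are such that their dual exponentials form a basis of $\Fil^0M_{x,\dR}$, then
\[
\{a,b\}(x)=\frac{L_\Sigma(\Ad f,1)}{\per_\C(\exp^*\partial_1\wedge\exp^*\partial_2\otimes\eb^{-1})}\,
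(\partial_1a\,\partial_2b-\partial_2a\,\partial_1b).
\]
Its values generate the Fitting ideal of $H^2(\Z[1/\Sigma],T)$.
\end{Cor}

For instance, let $a$ and $b$ be Hecke operators. The right-hand side is then integral, and it takes congruent values modulo $\varpi^m$ at two forms which are congruent modulo $\varpi^m$, whatever their weights and levels. On the smooth part of the deformation space with fixed determinant, the bracket is a symplectic structure. It may be compared with that of W.~Goldman on character varieties \cite{Gol}.

\paragraph{Relation with earlier work}
The link between $L(\Ad f,1)$, congruences and Selmer groups is due to H.~Hida \cite{Hida}, M.~Flach \cite{Flach} and A.~Wiles \cite{Wiles}. F.~Diamond, M.~Flach and L.~Guo \cite{DFG} proved the Bloch--Kato formula when $p$ is prime to the level and $p>k$. For ordinary forms, adjoint zeta elements are built from congruence modules in \cite{Urban,IKMU}, where Galois cohomology is likewise read as a tangent space, and an Euler system is built from Hilbert modular surfaces in \cite{LZ}. Effective bounds for adjoint Selmer groups are given in \cite{KP}. None of these works constructs an element over the whole of $\Spec R$.

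\paragraph{Method}
The inverse of $\Delta_\Sigma(T)$ is the dualizing module $\omega_R$, so we look for a volume form. Completed homology satisfies two dualities. One is Poincar\'e duality, which is global. The other is local, comes from Colmez's extension $D\boxtimes\mathbf P^1$, and holds fibre by fibre over $\Spec R$. Their ratio is a generator of $\omega_R$ (theorem \ref{TheoVolume}). At a classical point this generator is a class in $H^3(\mathfrak{sl}_2)$, which we compute in Colmez's Kirillov model (theorem \ref{TheoValue}). The answer contains the same factor $(k-1)!$ as the Rankin--Selberg integral.

The deepest input is the theorem of Colmez and Wang which normalizes M.~Emerton's factorization of completed cohomology by $q$-expansions. Duality over Iwasawa algebras for representations of $\GL_2(\qp)$ was studied by J.~Kohlhaase \cite{Koh}. That the failure of a Hodge--Tate representation to be de Rham is measured by a power of the lowering operator is an idea found in the work of G.~Dospinescu \cite{Dos,Dos2} and L.~Pan \cite{Pan}.

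\paragraph{Notations}
We enlarge $E$ freely, which is harmless by the uniqueness in theorem \ref{Main}. We fix a generator $\zeta$ of $\zp(1)$, and put $X=[\zeta]-1$ and $t=\log[\zeta]$. The character $\chi$ has Hodge--Tate weight $1$. We write $G=\GL_2(\qp)$, $K_r=1+p^rM_2(\zp)$ for $r\geq1$, $\Lambda=\Ocal[[K_1]]$ and $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$. The usual basis of $\mathfrak{sl}_2$ is $h,u^+,u^-$. Homomorphisms from compact modules are continuous. \emph{The symbol $\pm$ always denotes a sign which does not depend on the classical point considered.}

\section{The Equivariant Tamagawa Number Conjecture for adjoint motives}
\subsection{Realizations}
Let $\ell\in\Sigma$. A vector in a smooth representation of $\GL_2(\Q_\ell)$ is \emph{depleted at $\ell$} if it is fixed by $\left(\begin{smallmatrix}\Z_\ell^\times&\Z_\ell\\0&1\end{smallmatrix}\right)$ and killed by $\sum_{b=0}^{\ell-1}n(b/\ell)$. In a Kirillov model, the depleted vectors are the multiples of the characteristic function of $\Z_\ell^\times$.

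Fix an integer $m_0$ large enough for theorem \ref{TheoCW} to hold. For $\ell\in\Sigma\setminus\{p\}$, let $U_\ell$ be the conjugate by $\diag(\ell^{-1},1)$ of the principal congruence subgroup of level $\ell^{m_0}$. It is normalized by $n(1/\ell)$ and by $\diag(\Z_\ell^\times,1)$. Put
\[
N_0=\prod_{\ell\in\Sigma\setminus\{p\}}\ell,\qquad N=N_0^{m_0},\qquad \phi=\prod_{\ell\in\Sigma\setminus\{p\}}(\ell-1).
\]
Let $Y_r/\Q$ be the modular curve of level $K_r\prod U_\ell$. It is isomorphic to $Y(Np^r)$. We write $(\ ,\ )_r$ for $\phi^{-1}$ times the Poincar\'e pairing on the non-Eisenstein part of its geometric cohomology.

Let $\Tcal$ be the rational Tate module of the universal elliptic curve. At infinite level it has a tautological basis $e_1,e_2$, which spans the standard representation of $K_1$. At the cusp $\infty$ we have $e_1=\zeta$ and $e_2=q^\flat$. Let $\omega_\can$ be the canonical differential of the Tate curve. Then $\db=\omega_\can\wedge\nabla_{q\,d/dq}\omega_\can$ is a horizontal basis of the determinant of de Rham cohomology. The complex periods of $\omega_\can$ along $e_1,e_2$ are $2\pi i$ and $\log q$, so $\db(e_1\wedge e_2)=2\pi i$. The $p$-adic periods are
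\begin{equation}\label{EqPeriods}
\omega_\can(e_1)=\vartheta,\quad\omega_\can(e_2)=\log(q/[q^\flat]),\quad\db(e_1\wedge e_2)=\vartheta,\qquad\text{where }\vartheta=-t.
\end{equation}
The sign of $\vartheta$ is forced by Galois equivariance. Changing the sign of the comparison isomorphism on $H^1$ would not change $\db(e_1\wedge e_2)$.

Let $x$ be classical, attached to $(f,j)$, and put $n=k-2$ and $j'=-n-j$. Consider
\[
W=\Sym^n\Tcal\otimes(\det\Tcal)^j,\qquad W'=\Sym^n\Tcal\otimes(\det\Tcal)^{j'},
\]
viewed either as local systems or as representations of $K_1$. They are dual to each other by $(a^n,b^n)=(a\wedge b)^n$. Their highest weight vectors are $w_0=e_1^n(e_1\wedge e_2)^j$ and $w_0'=e_1^n(e_1\wedge e_2)^{j'}$.

For $r$ large, let $\Vcal_x\subset H^1(Y_{r,\bar\Q},W^\vee)$ be the part of the Hecke eigenspace of $f$ which is depleted at every prime of $\Sigma$. It is isomorphic to $V_x^*$, and it is the \'etale realization of a motive of rank two \cite{Scholl}. The nontrivial step of the Hodge filtration of this motive is spanned by
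\[
\omega_f=\sum_{(m,\Sigma)=1}a_m(f)q^m\cdot\omega_\can^n\,\db^j\,\frac{dq}q,
\]
where $\omega_\can^n$ is the functional $a^n\mapsto\omega_\can(a)^n$. Complete $\omega_f$ to a basis $\omega_f,\eta_f$, with dual basis $\omega_f^*,\eta_f^*$.

Define $\Vcal'_x$ and $\omega_{f'}$ in the same way from $W'$ and the complex conjugate form $f'$ of $f$. The pairing $(\ ,\ )_r$ maps $\Vcal_x\times\Vcal_x'$ to $E(-1)$.

\subsection{The motivic fundamental line}\label{SubMotivic}
We identify $V_x$ with the dual of $\Vcal_x$, and $M_x$ with its motive of traceless endomorphisms. The space $\Fil^0M_{x,\dR}$ is the stabilizer of the line of $\eta_f^*$. It contains the elements $\nb,\hb$ defined by
\[
\nb\,\omega_f^*=(\eta_f,\omega_{f'})_r\,\eta_f^*,\quad\nb\,\eta_f^*=0,\qquad\hb\,\omega_f^*=\omega_f^*,\quad\hb\,\eta_f^*=-\eta_f^*.
\]
The transpose of $\nb$ is $a\mapsto(a,\omega_{f'})_r\,\omega_f$.

Choose a basis of the Betti realization in which complex conjugation is $c=\diag(1,-1)$. The basis $\eb=(2\pi i)^{-2}E_{12}\wedge E_{21}$ of $\Det M_{x,B}(-1)^+$ does not depend on this choice. The same formula, with $\zeta$ in place of $2\pi i$, defines a basis $\eb$ of $\Det_RT(-1)^+$ which specializes to it.

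\begin{Prop}\label{PropPeriod}
\begin{enumerate}
\item We have $H^2(\Z[1/\Sigma],T_x)=0$, and $\exp^*$ is an isomorphism from $H^1(\Z[1/\Sigma],T_x)$ to $\Fil^0D_\dR(T_x)$. In particular $R[1/p]$ is smooth at $x$.
\item We have
\[
\per_\C(\nb\wedge\hb\otimes\eb^{-1})=\pm(-1)^j\,N^4N_0^{-2}\,\phi\,(1-p^{-1})^2\,p^{4r}\,(k-1)!\;L_\Sigma(\Ad f,1).
\]
In particular $\nb\neq0$, the motive $M_x$ is critical and $\z_\Sigma(M_x)$ exists.
\end{enumerate}
\end{Prop}
\begin{proof}
The local components of $f$ are generic. Hence $H^1(\Q_\ell,T_x)=H^1_f(\Q_\ell,T_x)$ for $\ell\neq p$, and the kernel $H^1_g(\qp,T_x)$ of $\exp^*$ equals $H^1_f(\qp,T_x)$. The kernel of $\exp^*$ on global cohomology is therefore $H^1_f(\Q,T_x)$. This vanishes by \cite[Theorem B]{NT}, because $f$ does not have complex multiplication by a subfield of $\Q(\zeta_{p^\infty})$. Since $\dim H^1=2+\dim H^2$ and $\dim\Fil^0=2$, the first assertion follows.

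The period map projects onto the $(-1)$-eigenspace of $c$. It therefore sends $A\wedge B\otimes\eb^{-1}$ to $\frac12(2\pi i)^2\tr(c[A,B])$. As $[\nb,\hb]=2\nb$, we get
\[
\per_\C(\nb\wedge\hb\otimes\eb^{-1})=(2\pi i)^2\tr(c\nb)=-4\pi^2(c\,\omega_f,\omega_{f'})_r .
\]
The class $c\,\omega_f$ is obtained by conjugating the Fourier coefficients and then the Betti coefficients. The second operation sends $\db$ to $-\db$. At $\tau=u+iy$ we have $\bar\omega_\can\wedge\omega_\can=4\pi y\,\db$. Both forms descend to a geometrically connected curve, so all the components of $Y_r$ contribute equally. If $g$ is the depleted form attached to $f'$, this gives
\[
\phi\cdot(c\,\omega_f,\omega_{f'})_r=\pm(-1)^j(4\pi)^{k-1}\int_{Y_r(\C)}|g|^2y^k\,\frac{du\,dy}{y^2}.
\]
The volume of $Y_r(\C)$ is $\frac\pi6(Np^r)^4\prod_{\ell\in\Sigma}(1-\ell^{-1})(1-\ell^{-2})$. By the Rankin--Selberg method, the mean value of $|g|^2y^k$ is
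\[
\frac{(k-1)!}{(4\pi)^k}\,\res_{s=k}\sum_{(m,\Sigma)=1}\frac{|a_m(f)|^2}{m^s}
=\frac{(k-1)!}{(4\pi)^k}\,\frac6{\pi^2}\prod_{\ell\in\Sigma}\frac{1-\ell^{-1}}{1-\ell^{-2}}\;L_\Sigma(\Ad f,1).
\]
The formula follows because $\prod_{\ell\in\Sigma}(1-\ell^{-1})=\phi N_0^{-1}(1-p^{-1})$. It is valid for every complex embedding of the field of coefficients.
\end{proof}

\subsection{The fundamental line of the universal family}
We use the following known facts (\cite{Boc}, \cite[\S5.4 and \S7.3]{Em}; see also \cite{GN}). Under assumption \ref{Hyp}, $R$ is a reduced complete intersection, flat over $\Ocal$ of relative dimension $3$. It is equal to the corresponding localization of the Hecke algebra of completed cohomology. The classical points at which $V_x|G_{\qp}$ is absolutely irreducible are Zariski-dense.

Let $\omega_R$ be the dualizing module of $R$ over $\Ocal$. It is the determinant of the module of continuous differentials. At a smooth point of $R[1/p]$, its elements are alternating $3$-forms on the tangent space. We write $c_0$ for the tangent vector given by twisting by $1+\eps\log\chi$.

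\begin{Prop}\label{PropLine}
There is an isomorphism $\Delta_\Sigma(T)\simeq\omega_R^{-1}$ with the following property. Let $\mu$ be a basis of $\omega_R$ and let $\z$ correspond to $\mu^{-1}$. If $x$ is classical and $c_1,c_2$ is a basis of $H^1(\Z[1/\Sigma],T_x)$, then
\[
\z(x)=\frac p\phi\cdot\frac{c_1\wedge c_2\otimes\eb^{-1}}{\mu(c_0,c_1,c_2)}.
\]
\end{Prop}
\begin{proof}
As $p$ is odd, $R=R_0\hat\otimes B$. Here $R_0$ classifies deformations with a fixed determinant, $B$ is the completed group ring of the maximal abelian pro-$p$ quotient of $G_{\Q,\Sigma}$, and $V$ is the twist of the universal $V_0$ by the tautological character. So $T=T_0\otimes_{R_0}R$ with $T_0=\ad^0V_0$.

Since $H^0(\Q,\ad^0\rhobar)=0$, the complex $\RGamma(\Z[1/\Sigma],T_0)$ is represented by a map $d:C^1\to C^2$ of free modules, of ranks $s+2$ and $s$. For every $R_0$-module $J$ of finite length, the kernel of $d\otimes J$ is the module of continuous derivations from $R_0$ to $J$. Hence the cokernel of the transpose $d^*$ is $\Omega^1_{R_0/\Ocal}$. The ring $R_0$ is reduced and generically smooth of relative dimension $2$, so $d^*$ is injective. This identifies $\Det^{-1}\RGamma(\Z[1/\Sigma],T_0)$ with $\omega_{R_0}^{-1}$. At a smooth point it is the tautological identification of $\wedge^2H^1$ with the determinant of the tangent space.

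Next, $B=\Ocal[F][[Z]]$, where $F$ is a group of order $|\phi|_p^{-1}$ and $1+Z$ is the class of $1+p\in\zp^\times$. The dual of $\Ocal[F]$ is generated by $|F|^{-1}$ times the trace. So $\omega_B$ is generated by $|F|^{-1}dZ/(1+Z)$, whose value on $c_0$ is $|F|^{-1}\log(1+p)$ at every point. A multiple of it by a unit of $\zp$ has value $p/\phi$. We use this generator and $\eb$ to trivialize the remaining factors.
\end{proof}

\section{Completed cohomology}
\subsection{Colmez's extension}
Put $V'=V^*(1)$. For an $R$-module $J$, let $D_J$ be the $(\varphi,\Gamma)$-module of $(V\otimes_RJ)|G_{\qp}$. Let $\Dcal_J=D_J\boxtimes\mathbf P^1$, formed with the central character $\chi^{-1}\det V$. We use the $p$-adic local Langlands correspondence in the following form (\cite[Chapters II and V]{Col}, \cite{CD}, \cite[\S3]{Em}).

\begin{Theo}\label{TheoColmez}
There are compact $R[G]$-modules $P$ and $P'$, topologically free over $R$ and attached to $V$ and $V'$, with the following properties.
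\begin{enumerate}
\item For $J$ of finite length there is an exact sequence of representations of $G$ and of $\Lambda$-modules
\begin{equation}\label{EqColmez}
0\to P\otimes_RJ\to\Dcal_J\to\Pi_J\to0,\qquad\Pi_J=\Hom_R(P',J),
\end{equation}
which is functorial and exact in $J$. By passing to the limit, the same holds when $J$ is finite over $\Ocal$ or over $E$. The roles of $V$ and $V'$ may be exchanged, and we put $\Pi'_J=\Hom_R(P,J)$.
\item Suppose that $J$ is finite over $E$ and that $\det V$ acts on $J$ through $E^\times$. Let $P_J^\an$ be the dual of the space of locally analytic vectors of $\Pi'_{J^*}$. There is an exact sequence of modules over the distribution algebra $D(K_1,E)$
\[
0\to P_J^\an\to D_{J,\rig}\boxtimes\mathbf P^1\to\Pi_J^\an\to0 .
\]
The pull-back of \eqref{EqColmez} to $\Pi_J^\an$ maps $\Lambda$-linearly to this sequence, by the natural map on the left and the identity on the right.
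\end{enumerate}
\end{Theo}

Exactness in $J$ holds because, by the second part of assumption \ref{Hyp}, the residual representation of $G$ has no finite-dimensional subquotient. We write $P_x$ and $\Pi_x$ when $J$ is the residue field of a point $x$. If $V_x|G_{\qp}$ is absolutely irreducible, the continuous $G$-endomorphisms of $\Pi_x$ are scalars.

\subsection{The Kirillov model}
Let $J$ be as in the second part of theorem \ref{TheoColmez}. Put $U=V\otimes_RJ$ and $\check U=U^*(1)$, and let $\mathscr H=\ker\chi|G_{\qp}$. Set
\[
\tilde D(U)=(\tilde{\mathbf B}\otimes U)^{\mathscr H},\qquad\tilde D^+(U)=(\tilde{\mathbf B}^+\otimes U)^{\mathscr H}.
\]
Colmez embeds $\tilde D(U)$ in $\Dcal_J$, in such a way that $\diag(p,1)$, $\diag(a,1)$ and $n(b)$ act by $\varphi$, $\sigma_a$ and $[\zeta]^b$. The intersection of $\tilde D(U)$ with $P\otimes_RJ$ is $\tilde D^+(U)$. The duality between $P'\otimes_RJ^*$ and $\Pi_J$ is induced by
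\[
\{z,y\}=\res_0\Res_{\zp}\langle\sigma_{-1}z,y\rangle,\qquad z\in\tilde D(\check U),\ y\in\tilde D(U),
\]
where $\zeta$ is identified with $dX/(1+X)=dt$. See \cite[\S II.1 and Corollaire II.2.9]{Col}.

Let $\xi=X/\varphi^{-1}(X)$. The group $H^1(\mathscr H,\tilde{\mathbf B}^+\otimes U)$ is almost zero, so it has no $\xi$-torsion. Hence
\[
\tilde D^+(U)[1/\xi]/\tilde D^+(U)=(\mathbf B_\dR/\mathbf B_\dR^+\otimes U)^{\mathscr H}.
\]
In this way Fontaine's module $\Kcal(U)=\bigcup_mD_{\dif,m}(U)/D^+_{\dif,m}(U)$ becomes a subspace of $\Pi_J$. It is the part of Colmez's Kirillov model which is supported on $\zp^\times$. Let $\mathrm{Tr}$ be Tate's normalized trace from $\mathbf B_\dR^{\mathscr H}$ to $\qp((t))$.

\begin{Prop}\label{PropKirillov}
\begin{enumerate}
\item For $z\in\tilde D^+(\check U)$ and $y\in\Kcal(U)$,
\[
\{z,y\}=(1-p^{-1})\res_{t=0}\mathrm{Tr}\langle\sigma_{-1}z,y\rangle .
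\]
\item The space $\Kcal(U)$ is contained in $\Pi_J^\an$. On it $u^+$ acts by $t$, and $\diag(1,0)\in\mathfrak{gl}_2$ acts by the infinitesimal generator $\nabla$ of $\Gamma$.
\end{enumerate}
\end{Prop}
This is due to Colmez \cite[Chapter VI]{Col}; see also \cite{Dos,Dos2}. We recall the argument, because we need the exact constant and because our $U$ need not be irreducible of dimension two.
\begin{proof}
For the first assertion, we must show that $\res_0\Res_{\zp}(g\,dt)=(1-p^{-1})\res_{t=0}\mathrm{Tr}(g)\,dt$ for $g\in\xi^{-s}(\tilde{\mathbf B}^+)^{\mathscr H}$. By continuity we may take $g=[\zeta]^b\xi^{-s}$ with $b\in p^{-m}\Z$ and $m\geq1$. The left-hand side is unchanged when $g$ is replaced by $\varphi^m(g)$. The latter is a rational function whose poles in the open unit disc are the points where $1+X$ is a primitive $p^m$-th root of unity. We sum the residues, using the local parameter given by $1+X=\zeta_{p^m}e^{t/p^m}$. The result is $p^{-m}[\qp(\zeta_{p^m}):\qp]\res_{t=0}\mathrm{Tr}(g)\,dt$, as required.

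Now let $y\in D_{\dif,m}(U)/D^+_{\dif,m}(U)$ with $m$ large. The right-hand side of the formula depends on $z$ only through its normalized trace to level $m$. That trace is
\[
\varphi^{-m}\Res_{\zp}\bigl(\diag(p^m,1)z\bigr)\in D^+_{\dif,m}(\check U).
\]
Written in this way, the formula makes sense on $D^\natural(\check U)\boxtimes\qp$, in which $\tilde D^+(\check U)$ is dense \cite[\S IV.2]{Mirab}. By continuity it holds for all $z$ in the dual of $\Pi_J$.

The restriction map $\Res_{\zp}$ sends the Fr\'echet space $(\Pi_J^\an)^*$ continuously to $D_\rig(\check U)$, hence to the sections on a fixed annulus. For $m$ large the formula therefore extends $\{\cdot,y\}$ continuously to $(\Pi_J^\an)^*$. As $\Pi_J^\an$ is reflexive, $y$ lies in it. The formulas for the Lie algebra follow by differentiating the action of $n(b)$ and $\diag(a,1)$.
\end{proof}

\subsection{The factorization of completed cohomology}
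Let $\mgot$ and $\mgot'$ be the maximal ideals of the Hecke algebra at which the reductions of $V^*$ and $V'^*$ occur in cohomology. Consider the completed cohomology of the tower $(Y_r)$ with coefficients in $\Ocal$, localized at $\mgot$. Let $\tilde H$ be its part depleted at all $\ell\in\Sigma\setminus\{p\}$. Define $\tilde H'$ likewise from $\mgot'$. A class $\gamma\in H^1(Y_{r,\bar\Q},W^\vee)$ and a vector $w\in W$ give a class $\gamma(w)$ in completed cohomology, which is $K_r$-equivariant in $w$. We write $P^*=\Hom_\Ocal(P,\Ocal)$, and similarly for $P'$.

\begin{Theo}[Emerton, Colmez--Wang]\label{TheoCW}
If $m_0$ is large, there is an $R[G_\Q\times G]$-linear isomorphism $\iota:V^*\otimes_RP'^*\to\tilde H$ with the following property. Let $x$ be classical, identify $V_x^*$ with $\Vcal_x$, and let $r$ be large. There is a $K_r$-equivariant map $v:W\to\Pi_x$ such that
\[
v(w_0)=\vartheta^{n+j}\omega_f^*\in\Kcal(V_x),\qquad\iota(\gamma\otimes v(w))=\gamma(w)\quad(\gamma\in\Vcal_x,\ w\in W).
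\]
The same holds for $V'$ and $\tilde H'$.
\end{Theo}

An isomorphism was first constructed in \cite{Em}. The normalized integral one is \cite[Th\'eor\`eme 0.2, Remarque 0.3 and \S0.2]{CW}, restricted to the vectors depleted away from $p$. It requires that $\rhobar$ be absolutely irreducible and that $\rhobar|G_{\qp}$ be non-scalar.

Here is how the normalization of \cite{CW} reads in our conventions. Restrict a class to the perfectoid disc around the cusp $\infty$ and take the coefficient of $[q^\flat]$. This is a functional on $\tilde H$ with values in $\tilde{\mathbf A}/\tilde{\mathbf A}^+$. The isomorphism $\iota$ identifies it with $\gamma\otimes y\mapsto\langle\gamma,y\rangle$ for $y\in\tilde D/\tilde D^+$. The explicit reciprocity law of \cite{CW} evaluates it on classical classes. On $\gamma(w_0)$ it gives, up to a fixed sign which we absorb in $\iota$, the first Fourier coefficient of the Hodge--Tate image of $\gamma(w_0)$. By \eqref{EqPeriods} this coefficient is $\vartheta^{n+j}\langle\gamma,\omega_f^*\rangle\in t^{-1}\mathbf B_\dR^+/\mathbf B_\dR^+$. A sign depending only on $k$ would be immaterial, since we use the theorem once for $V$ and once for $V'$.

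We need two further known results.
\begin{itemize}
\item Completed homology localized at a non-Eisenstein ideal is a finite free $\Lambda$-module, and its coinvariants give homology at finite level \cite[\S5.3]{Em}.
\item The Casimir operator acts on the locally analytic vectors of completed cohomology through a function on the rigid generic fibre of $R$ \cite{DPS}. In particular, if $E[\eps]$ is a quotient of $R[1/p]$ with $\eps^2=0$, it acts on $\Pi_{E[\eps]}^\an$ by an element of $E[\eps]$.
\end{itemize}

\subsection{Poincar\'e duality}
For $K\subset K_1$ open and $Z$ an $\Ocal[[K]]$-module, put $H^i(K,Z)=\Ext^i_{\Ocal[[K]]}(\Ocal,Z)$. For compact or discrete $Z$ this is continuous cohomology. The group $K$ satisfies Poincar\'e duality in dimension $4$.

The group $K_r$ is uniform, with Lie algebra $p^r\mathfrak{gl}_2(\zp)$. By the integral form of Lazard's isomorphism \cite{Laz,HKN}, the map
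\begin{equation}\label{EqLazard}
\int_{K_r}:H^4(K_r,\zp)\longrightarrow H^4(\mathfrak{gl}_2,\qp)\longrightarrow\qp,\qquad a\longmapsto p^{4r}a(1,h,u^+,u^-),
\end{equation}
is an isomorphism onto $\zp$. These orientations are compatible with corestriction, so they define an orientation of every $K$. As $G$ is unimodular and acts trivially on $\wedge^4\mathfrak{gl}_2$, they are also compatible with conjugation. We obtain isomorphisms $H^4(K,Z)\simeq Z_K$ under which restriction becomes the transfer.

\begin{Prop}\label{PropPoincare}
The $\Lambda$-modules $P$ and $P'$ are finite free. Poincar\'e duality gives $R$-linear isomorphisms $H^4(K,P)\simeq(P'^*)^K$, and hence $R[G]$-linear isomorphisms
\begin{equation}\label{EqPD}
\varinjlim_KH^4(K,P/\varpi^m)\simeq P'^*/\varpi^m .
\end{equation}
\end{Prop}
\begin{proof}
Let $\ell\in\Sigma\setminus\{p\}$. Take invariants under the pro-$\ell$ group $\left(\begin{smallmatrix}1+\ell\Z_\ell&\Z_\ell\\0&1\end{smallmatrix}\right)$. This gives a direct summand of cohomology, on which the affine group of $\mathbb F_\ell$ acts, the translations being the $n(b/\ell)$. Depleted vectors lie in the sum of the eigenspaces of the $\ell-1$ nontrivial characters $\psi$ of the translations. The group $\mathbb F_\ell^\times$ permutes these eigenspaces simply transitively. Summing over $\mathbb F_\ell^\times$ therefore identifies one eigenspace with the depleted part. The eigenspaces for $\psi$ and $\psi^{-1}$ are in perfect duality, and the identification multiplies the pairing by $\ell-1$.

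It follows that $\tilde H$ and $\tilde H'$ are direct summands of completed cohomology. By theorem \ref{TheoCW}, $P$ and $P'$ are then finite projective, hence free, over $\Lambda$. It also follows that $\phi^{-1}$ times the Poincar\'e pairing is a perfect pairing $\tilde H^K\times\tilde H'^K\to\Ocal(-1)$.

This pairing is $R$-balanced and Galois-equivariant. The map $R[G_\Q]\to\End_R(V)$ is onto, because $\rhobar$ is absolutely irreducible. So the pairing is the product of the tautological pairing $V^*\times V'^*\to R(-1)$ with a perfect $R$-balanced pairing $(P'^*)^K\times(P^*)^K\to\Ocal$. This gives $P_K\simeq(P'^*)^K$. Poincar\'e duality exchanges transfer and pull-back, and it is invariant under $G$. We may thus pass to the limit.
\end{proof}

Let $x$ be classical. We identify $V_x^*$ with $\Vcal_x$. We identify $V_x'^*$ with $\Vcal_x'$ in such a way that the tautological pairing is $(\ ,\ )_r$; this is possible by proposition \ref{PropPeriod}. Let $v:W\to\Pi_x$ and $v':W'\to\Pi_x'$ be given by theorem \ref{TheoCW}.

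Poincar\'e duality with coefficients attaches to $v$ a class $[v]\in H^4(K_r,\Hom(W,P[1/p]))$. After choosing a lattice in $W$, its reduction modulo $\varpi^m$ corresponds to $v$ under \eqref{EqPD}. Let $(w_i)$ and $(w_i')$ be dual bases of $W$ and $W'$. We regard $v'$ as the invariant functional $a\mapsto\sum_i\langle a(w_i),v'(w_i')\rangle$ on $\Hom(W,P[1/p])$. Our identifications say that
\begin{equation}\label{EqOne}
\int_{K_r}v'_*[v]=\pm1 .
\end{equation}

\section{Two results on the dualizing module}
\subsection{The volume form}
Call $y=(y_1,y_2,y_3)$ a \emph{parameter system} of $R$ if $A_y=R/(y)$ is finite over $\Ocal$. Then $y$ is a regular sequence and $A_y$ is free over $\Ocal$. We recall the properties of the Grothendieck residue $\Res_y:\omega_R\to\Hom_\Ocal(A_y,\Ocal)$ (see \cite{Kunz}).
\begin{itemize}
\item It identifies $\omega_R/(y)$ with the dual of $A_y$.
\item It identifies $\omega_R/\varpi^m$ with the dual of $\varinjlim_yA_y/\varpi^m$. When $y'\equiv uy\bmod\varpi^m$ for a matrix $u$, the transition map is multiplication by $\det u$.
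\item Let $x$ be a reduced $E$-point of $A_y[1/p]$, with idempotent $1_x$. Then $\Res_y(\mu)(1_x)$ is the value at $x$ of $\mu/dy_1\wedge dy_2\wedge dy_3$.
\end{itemize}

Put $J=A_y/\varpi^m$ and $P_m=P/\varpi^m$. Since $P$ is flat over $R$, the Koszul complex of $y$ and the sequence \eqref{EqColmez} splice to an exact sequence
\begin{equation}\label{EqSplice}
0\to P_m\to P_m^{3}\to P_m^{3}\to P_m\to\Dcal_J\to\Pi_J\to0 .
\end{equation}
The representation $\Pi_J$ is smooth. Composing the four connecting maps and using \eqref{EqPD}, we obtain an $R[G]$-linear map
\[
\partial_y:\Hom_R(P',J)=\varinjlim_KH^0(K,\Pi_J)\longrightarrow\varinjlim_KH^4(K,P_m)=\Hom_\Ocal(P',\Ocal/\varpi^m).
\]

\begin{Theo}\label{TheoVolume}
There is a unique $\mu\in\omega_R$ such that $\partial_y$ is composition with $\Res_y(\mu)$, for all $y$ and $m$. It is a basis of $\omega_R$.
\end{Theo}
\begin{proof}
Suppose that $y'\equiv uy\bmod\varpi^m$. There is a morphism from the Koszul complex of $y$ to that of $y'$ which is the identity on the first term and $\det u$ on the last. As \eqref{EqColmez} is functorial, $\partial_{y'}\circ(\det u)=\partial_y$. The maps $\partial_y$ are also compatible as $m$ varies. Passing to the limit and dualizing, we get a continuous $R[G]$-linear map $P'\to P'\otimes_R\omega_R$.

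Every continuous $R[G]$-endomorphism of $P'$ lies in $R$. Indeed, it is scalar at each point where $V_x|G_{\qp}$ is absolutely irreducible. These points are dense, $R$ is reduced and $P'$ is topologically free over $R$, so its matrix is scalar. Our map is thus multiplication by some $\mu\in\omega_R$.

Now take $m=1$. We claim that $\partial_y$ is injective. An element of $\Dcal_J$ fixed by an open subgroup has its restriction to $\zp$ killed by some $(1+X)^{p^s}-1$, which is invertible on $D_J$. The same holds for its translate by the Weyl element, so the element is zero. Hence the first connecting map is injective. Next, $P_1$ is free over $\mathbb F[[K]]$, so $H^i(K,P_1)=0$ for $i<4$. Hence the three other connecting maps are injective, and the claim follows.

In particular $\partial_y$ does not kill the nonzero subspace $\Hom_R(P',\operatorname{soc}J)$. So $\Res_y(\mu)$ is nonzero on the socle of the Gorenstein ring $J$. It therefore generates the dual of $J$, and $\mu$ generates $\omega_R$ by Nakayama's lemma.
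\end{proof}

\subsection{Its value at classical points}
\begin{Theo}\label{TheoValue}
Let $x$ be classical. Let $c_1,c_2\in H^1(\Z[1/\Sigma],T_x)$ satisfy $\exp^*c_1=\nb$ and $\exp^*c_2=\hb$. Then
\[
\mu(c_0,c_1,c_2)=\pm4\,(-1)^j\,(1-p^{-1})\,p^{4r}\,(k-1)! .
\]
\end{Theo}
\begin{proof}
We keep the identifications and the maps $v,v'$ which give \eqref{EqOne}. A tangent vector $c$ at $x$ makes $E[\eps]$ an $R$-module. It thus defines self-extensions of $P_x$, $\Pi_x$ and $\Pi_x'$. We also write $c$ for their connecting maps. We write $\delta$ for the connecting map of \eqref{EqColmez} at $x$.

\paragraph{Step 1: a formula in group cohomology.}
We claim that
\begin{equation}\label{EqGroup}
\mu(c_0,c_1,c_2)=\pm\int_{K_r}v'_*\,c_0\,c_2\,\delta\,c_1(v),\qquad v\in H^0(K_r,\Hom(W,\Pi_x)).
\end{equation}
Let $\pid$ be the kernel of $x$. The ring $R_\pid$ is regular of dimension $3$. By prime avoidance, there is a parameter system $y$ in $\pid$ which generates $\pid R_\pid$. Then $E$ is a factor of $A_y[1/p]$, and $\Pi_x$ is a direct summand of $\Pi_{A_y}[1/p]$.

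Pass to the limit over $m$ in \eqref{EqSplice}, invert $p$, apply $\Hom(W,-)$, and consider the image of $v$ under the four connecting maps. By theorem \ref{TheoVolume} it is $\Res_y(\mu)(1_x)\cdot[v]$. This can be checked modulo $\varpi^m$ after restricting to a subgroup which acts trivially on the reduction of a lattice of $W$; the restriction is injective because $P$ is free. Now apply $v'_*$ and \eqref{EqOne}. The result is $\pm\mu(b_1,b_2,b_3)$, where $(b_i)$ is the basis of the tangent space dual to $(dy_i)$.

On the other hand, $v'$ factors through $P_x$. The Koszul complex, pushed out along $R\to E$, represents the class $\pm b_1b_2b_3$ in $\Ext^3_{R[1/p]}(E,E)$, which is the third exterior power of the tangent space. As $P\otimes_R-$ is exact, we obtain
\[
\mu(b_1,b_2,b_3)=\pm\int_{K_r}v'_*\,b_1b_2b_3\,\delta(v).
\]
Both sides are alternating and trilinear, so this holds for any three tangent vectors. Finally $c_1\delta=-\delta c_1$, because \eqref{EqColmez} is exact in $J$. This proves \eqref{EqGroup}.

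\paragraph{Step 2: passage to the Lie algebra.}
The deformation $c_0$ twists the action of $K_r$ by $1+\eps\log\det$. Its connecting map is thus the cup-product with $\log\det$, which corresponds to the trace of $\mathfrak{gl}_2$. By \eqref{EqLazard},
\begin{equation}\label{EqTheta}
\mu(c_0,c_1,c_2)=\pm2p^{4r}\,\Theta(h,u^+,u^-),
\end{equation}
where $\Theta\in H^3(\mathfrak{sl}_2,E)$ is the image of $v'_*c_2\delta c_1(v)$.

The deformations $c_1$ and $c_2$ have constant determinant, and $v$ and $v'$ take locally analytic values. Passing to locally analytic vectors is exact on admissible representations \cite{ST}. By the second part of theorem \ref{TheoColmez}, we may therefore compute $v'_*c_2\delta c_1(v)$ with $\Pi_x^\an$, $P_x^\an$ and their extensions, all of which are $D(K_r,E)$-modules.

The ring $D(K_r,E)$ is flat over $\Ocal[[K_r]][1/p]$ by \cite{ST}. So for these modules $H^i(K_r,-)=\Ext^i_{D(K_r,E)}(E,-)$. Restriction to the enveloping algebra maps this to Lie algebra cohomology. That map is compatible with connecting maps, and for trivial coefficients it is Lazard's. Hence $\Theta$ is, up to sign, the cup-product of the following three cocycles of $\mathfrak{sl}_2$, contracted by the dualities between $P_x^\an$ and $\Pi_x'^{\an}$ and between $W$ and $W'$:
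\begin{align*}
e(Z)&=Zs-sZ&&\in\Hom(\Pi_x^\an,P_x^\an),\\
\alpha(Z)&=\eps^{-1}(Z\tilde v-\tilde vZ)&&\in\Hom(W,\Pi_x^\an),\\
\beta(Z)&=\eps^{-1}(Z\tilde v'-\tilde v'Z)&&\in\Hom(W',\Pi_x'^{\an}).
\end{align*}
Here $s$ is any linear section of $D_{\rig}\boxtimes\mathbf P^1\to\Pi_x^\an$. The map $\tilde v$ is any linear lift of $v$ to the deformation $c_1$, and $\tilde v'$ is any linear lift of $v'$ to the deformation $c_2$. We have moved $c_2$ from $P_x^\an$ to its dual $\Pi_x'^{\an}$, which costs only a sign, by the Leibniz rule.

\paragraph{Step 3: the cocycles $\alpha$ and $\beta$.}
Let $V_c$ be the deformation attached to $c\in H^1(\qp,T_x)$. By the definition of $\exp^*$, the cocycle $c$ differs from $\exp^*(c)\log\chi$ by the coboundary of some $b\in\mathbf B_\dR^+\otimes T_x$. Multiplication by $1-\eps b$ preserves the $\mathbf B_\dR^+$-lattice. It gives, for $m$ large, an identification
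\[
D_{\dif,m}(V_c)=\qp(\zeta_{p^m})((t))\otimes D_\dR(V_x)[\eps],\qquad\nabla=t\frac d{dt}+\eps\exp^*(c),
\]
in which $D_{\dif,m}^+(V_c)$ has basis $t^{n+j+1}\omega_f^*$ and $t^j\eta_f^*$. The identity matrix of $\mathfrak{gl}_2$ acts by the weight $n+2j$ of the central character. So on $\Kcal(V_c)$ we have $u^+=t$ and $h=2\nabla-n-2j$.

Take $c=c_1$ and $y_0=\vartheta^{n+j}\omega_f^*\in\Kcal(V_{c_1})$. This vector lifts $v(w_0)$. It satisfies $u^+y_0=0$ and $hy_0=ny_0$, because $t^{n+j}\nb\,\omega_f^*\in D^+_{\dif,m}$. The Casimir operator $2u^-u^++h+\frac12h^2$ acts by an element of $E[\eps]$, and evaluating on $y_0$ shows that this element is $n+\frac12n^2$. Hence
\[
u^-u^+=\tfrac14(n-h)(n+h+2).
\]
Applying this to $t^{j+i-1}\omega_f^*$ gives
\[
u^-(t^{j+i}\omega_f^*)=(n+1-i-\eps\nb)(i+\eps\nb)\,t^{j+i-1}\omega_f^*\quad\text{in }\Kcal(V_{c_1}).
\]
For $1\leq i\leq n$ the terms in $\eps$ lie in $D_{\dif,m}^+$, and the right-hand side is $i(n+1-i)\,t^{j+i-1}\omega_f^*$. For $i=0$ it is $\eps(n+1)\,t^{j-1}\nb\,\omega_f^*$. Therefore
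\begin{equation}\label{EqBGG}
(u^-)^{n+1}y_0=\eps y_1,\qquad y_1=(-1)^{n+j}\,n!\,(n+1)!\;t^{j-1}\nb\,\omega_f^*\in\Kcal(V_x).
\end{equation}
Note that $u^+y_1=0$.

Define $\tilde v$ by $\tilde v((u^-)^iw_0)=(u^-)^iy_0$ for $0\leq i\leq n$. Since $y_0$ is a highest weight vector of weight $n$, we have $\alpha(h)=\alpha(u^+)=0$. The map $\alpha(u^-)$ kills the weight vectors other than the lowest one, $w_n=(u^-)^nw_0/n!=e_2^n(e_1\wedge e_2)^j$. It sends $w_n$ to $y_1/n!$. The vector dual to $w_n$ in the weight basis of $W'$ is $(-1)^nw_0'$.

Now consider $V'$ and its deformation $c_2$. Put $y_0'=v'(w_0')=\vartheta^{-j}\omega_{f'}^*$. Under our identifications $\omega_{f'}^*$ is $\pm\eta_f/(\eta_f,\omega_{f'})_r$ modulo $\omega_f$, so that
\begin{equation}\label{EqPairing}
\langle\nb\,\omega_f^*,\omega_{f'}^*\rangle=\pm1 .
\end{equation}
The operator $\nabla$ of the dual deformation is $t\,d/dt-\eps\,{}^t\hb$, and $-{}^t\hb$ fixes $\eta_f$. We lift $y_0'$ by the same formula $\vartheta^{-j}\omega_{f'}^*$. The lift is killed by $u^+$, and $h$ acts on it by $n+2\eps$. Choosing it as $\tilde v'(w_0')$, we get
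\[
\beta(u^+)w_0'=0,\qquad\beta(h)w_0'=2y_0'.
\]
Only one of the six terms of the cup-product survives, and
\begin{equation}\label{EqOneTerm}
\Theta(h,u^+,u^-)=\pm\frac{2(-1)^n}{n!}\,\langle e(u^+)y_1,y_0'\rangle=\pm\frac{2(-1)^n}{n!}\,\langle u^+s(y_1),y_0'\rangle .
\end{equation}

\paragraph{Step 4: the residue.}
We take for $s(y_1)$ the image of a lift $\tilde y_1\in\xi^{-1}\tilde D^+(V_x)$ of $y_1$. This is allowed because $y_1$ is locally analytic. Put $Z=n(p^r)-1$. Then $Z\tilde y_1=(e^{p^rt}-1)\tilde y_1$ lies in $\tilde D^+(V_x)\subset P_x$.

We have $u^+=p^{-r}\frac{\log(1+Z)}Z\cdot Z$. The distribution $\log(1+Z)/Z$ has total mass one, and $y_0'$ is fixed by $n(\zp)$. Hence
\[
\langle u^+s(y_1),y_0'\rangle=\pm p^{-r}\{Z\tilde y_1,y_0'\}.
\]
The vector $y_0'$ has a simple pole, and $p^{-r}(e^{p^rt}-1)\equiv t\bmod t^2$. Proposition \ref{PropKirillov}, applied to $V_x'$, therefore gives
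\[
\langle u^+s(y_1),y_0'\rangle=\pm(1-p^{-1})\res_{t=0}\langle\sigma_{-1}(ty_1),y_0'\rangle .
\]
By \eqref{EqBGG}, $\sigma_{-1}(ty_1)=(-1)^nn!\,(n+1)!\,t^j\nb\,\omega_f^*$. Also $y_0'=(-1)^jt^{-j}\omega_{f'}^*$. The basis of $D_\dR(E(1))$ is $t^{-1}dt$, so by \eqref{EqPairing} the residue is $\pm(-1)^{n+j}n!\,(n+1)!$. Substituting in \eqref{EqOneTerm} gives
\[
\Theta(h,u^+,u^-)=\pm2(-1)^j(1-p^{-1})(n+1)! ,
\]
and the theorem follows from \eqref{EqTheta}.
\end{proof}

\subsection{Proof of theorem \ref{Main} and of its corollaries}
Let $\z$ be the basis of $\Delta_\Sigma(T)$ attached by proposition \ref{PropLine} to the basis $\mu$ of theorem \ref{TheoVolume}. Let $x$ be classical. By proposition \ref{PropLine} and theorem \ref{TheoValue},
\[
\per_p^{-1}\z(x)=\pm\frac{(-1)^j\,p}{4\,\phi\,(1-p^{-1})\,p^{4r}\,(k-1)!}\;\nb\wedge\hb\otimes\eb^{-1}.
\]
This element belongs to $\Delta(M_x)$. By proposition \ref{PropPeriod}, its complex period is
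\[
\pm\tfrac14(p-1)N^4N_0^{-2}\,L_\Sigma(\Ad f,1).
\]
The constant $u=\pm\frac14(p-1)N^4N_0^{-2}$ is a unit of $\zp$ and does not depend on $x$. So $\z_\Sigma(T)=u^{-1}\z$ is a basis with the required specializations. It is unique because $R$ is reduced and its classical points are dense. This proves theorem \ref{Main}.

Since $\Sigma$ contains all the ramified primes, $\Delta_\Sigma(T)\otimes_RA=\Delta_\Sigma(T\otimes_RA)$ for every quotient $A$ of $R$. Corollary \ref{CorETNC} follows.

For corollary \ref{CorBracket}, extend to $R$ the complex $d:C^1\to C^2$ of the proof of proposition \ref{PropLine}. The cokernel of $d^*$ is $\Omega^1_{R/B}$. Let $\lambda_1,\dots,\lambda_s$ be a basis of $(C^2)^*$. Using this basis and $\eb$, we view $\z_\Sigma(T)$ as a basis of $\wedge^{s+2}C^1$. For $a,b\in R$, lift their differentials to $\tilde a,\tilde b\in(C^1)^*$ and put
\[
\{a,b\}=(\tilde a\wedge\tilde b\wedge d^*\lambda_1\wedge\dots\wedge d^*\lambda_s)(\z_\Sigma(T)).
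\]
This does not depend on the lifts, since $\wedge^{s+1}(C^2)^*=0$. It is an alternating biderivation. Its values generate the ideal of $s\times s$ minors of $d$, which is the Fitting ideal of $H^2(\Z[1/\Sigma],T)$. At a classical point $d$ is onto, and $\{a,b\}(x)$ is the value of $da\wedge db$ on $\per_p\z_\Sigma(M_x)$. This is the stated formula. Uniqueness follows again from density. \qed

\begin{thebibliography}{99}\small
\bibitem{BK} S.~Bloch, K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.
\bibitem{Boc} G.~B\"ockle, \emph{On the density of modular points in universal deformation spaces}, Amer. J. Math. 123 (2001).
\bibitem{CLW} F.~Castella, Z.~Liu, X.~Wan, \emph{Kato's main conjecture for nonordinary modular forms}, arXiv:2608.29470.
\bibitem{Mirab} P.~Colmez, \emph{$(\varphi,\Gamma)$-modules et repr\'esentations du mirabolique de $\GL_2(\qp)$}, Ast\'erisque 330 (2010).
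\bibitem{Col} P.~Colmez, \emph{Repr\'esentations de $\GL_2(\qp)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque 330 (2010).
\bibitem{CD} P.~Colmez, G.~Dospinescu, \emph{Compl\'et\'es universels de repr\'esentations de $\GL_2(\qp)$}, Algebra Number Theory 8 (2014).
\bibitem{CW} P.~Colmez, S.~Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson-Kato}, arXiv:2104.09200.
\bibitem{DFG} F.~Diamond, M.~Flach, L.~Guo, \emph{The Tamagawa number conjecture of adjoint motives of modular forms}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).
\bibitem{Dos} G.~Dospinescu, \emph{Actions infinit\'esimales dans la correspondance de Langlands locale $p$-adique}, Math. Ann. 354 (2012).
\bibitem{Dos2} G.~Dospinescu, \emph{Extensions de repr\'esentations de de Rham et vecteurs localement alg\'ebriques}, Compos. Math. 151 (2015).
\bibitem{DPS} G.~Dospinescu, V.~Pa\v sk\=unas, B.~Schraen, \emph{Infinitesimal characters in arithmetic families of automorphic forms}, arXiv:2012.01041.
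\bibitem{Em} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$}, preprint, 2011.
\bibitem{Flach} M.~Flach, \emph{A finiteness theorem for the symmetric square of an elliptic curve}, Invent. Math. 109 (1992).
\bibitem{Fou} O.~Fouquet, \emph{$p$-adic properties of motivic fundamental lines}, arXiv preprint, April 2016.
\bibitem{Fou2} O.~Fouquet, \emph{The Equivariant Tamagawa Number Conjectures for modular motives with coefficients in Hecke algebra}, arXiv:2501.07105.
\bibitem{FW} O.~Fouquet, X.~Wan, \emph{The Iwasawa Main Conjecture for universal families of modular motives}, arXiv:2107.13726.
\bibitem{GN} T.~Gee, J.~Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).
\bibitem{Gol} W.~Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).
\bibitem{Hida} H.~Hida, \emph{Congruences of cusp forms and special values of their zeta functions}, Invent. Math. 63 (1981).
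\bibitem{HKN} A.~Huber, G.~Kings, N.~Naumann, \emph{Some complements to the Lazard isomorphism}, Compos. Math. 147 (2011).
\bibitem{IKMU} S.~Iyengar, C.~Khare, J.~Manning, E.~Urban, \emph{Congruence modules in higher codimension and zeta lines in Galois cohomology}, arXiv:2311.13070.
\bibitem{Kato} K.~Kato, \emph{Lectures on the approach to Iwasawa theory for Hasse--Weil $L$-functions via $B_\dR$, I}, Lecture Notes in Math. 1553, Springer, 1993.
\bibitem{KP} C.~Khare, S.~Patrikis, \emph{Effective bounds for adjoint Bloch--Kato Selmer groups of Hilbert modular forms}, arXiv:2611.33361.
\bibitem{KW} C.~Khare, J.-P.~Wintenberger, \emph{Serre's modularity conjecture I, II}, Invent. Math. 178 (2009).
\bibitem{Koh} J.~Kohlhaase, \emph{Smooth duality in natural characteristic}, Adv. Math. 317 (2017).
\bibitem{Kunz} E.~Kunz, \emph{Residues and duality for projective algebraic varieties}, University Lecture Series 47, Amer. Math. Soc., 2008.
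\bibitem{Laz} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).
\bibitem{LZ} D.~Loeffler, S.~L.~Zerbes, \emph{An Euler system for the adjoint of a modular form}, arXiv:2312.04665.
\bibitem{Nak} K.~Nakamura, \emph{Zeta morphisms for rank two universal deformations}, Invent. Math. 234 (2023).
\bibitem{NT} J.~Newton, J.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem{Pan} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves II}, arXiv:2209.06366.
\bibitem{ST} P.~Schneider, J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).
\bibitem{Scholl} A.~Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990).
\bibitem{Urban} E.~Urban, \emph{On Euler systems for adjoint Hilbert modular Galois representations}, J. Th\'eor. Nombres Bordeaux 33 (2021).
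\bibitem{Wiles} A.~Wiles, \emph{Modular elliptic curves and Fermat's last theorem}, Ann. of Math. 141 (1995).
\end{thebibliography}
\end{document}
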